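\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\epsilon{\varepsilon}

\title[Equilibrium $u$-states of typical diffeomorphisms]{Finiteness and exponential mixing of equilibrium $u$-states for almost every partially hyperbolic diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

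\begin{document}

\begin{abstract}
For almost every partially hyperbolic diffeomorphism, each H\"older potential whose $u$-pressure exceeds its ergodic averages has finitely many ergodic equilibrium $u$-states, and they are exponentially mixing up to a period. No Anosov factor and no condition on the center direction are needed, and almost every finite-dimensional family avoids the exceptional set. Without the condition on the pressure, finiteness fails on an open set of diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

A H\"older potential over a uniformly hyperbolic diffeomorphism has finitely many ergodic equilibrium states, and each of them mixes exponentially fast up to a period~\cite{Bow}. For a partially hyperbolic diffeomorphism $g$ of a closed manifold $M$, with splitting $TM=E^{cs}\oplus E^{uu}$, there is a version of the variational problem that only sees the strong-unstable foliation. It uses the partial entropy $h^u_\mu(g)$ along that foliation, or \emph{$u$-entropy}. The \emph{$u$-pressure} of a continuous function $\phi:M\to\RR$ is
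$$
P^u(g,\phi)=\sup_\mu\Big(h^u_\mu(g)+\int\phi\,d\mu\Big),
$$
where $\mu$ ranges over the invariant probabilities. Hu, Wu, Zhu~\cite{HWZ} showed that the supremum is attained. The maximizers are the \emph{equilibrium $u$-states}. For $\phi=0$ they are the \emph{measures of maximal $u$-entropy}.

Ures, Viana, F.~Yang, J.~Yang~\cite[Theorem~A]{UVYY} proved that there are finitely many ergodic measures of maximal $u$-entropy under two hypotheses: $g$ factors over an Anosov automorphism, and its center is $c$-mostly contracting. They also showed that the supports are disjoint and split into finitely many $u$-minimal components. They proposed, as the long term goal of the theory, finiteness and fast decay of correlations for generic partially hyperbolic diffeomorphisms and any given H\"older potential.

The later results known to us keep some structural hypothesis. Exponential convergence to transverse measures was obtained in~\cite{UVYY2} under the same two assumptions. Zhang~\cite{Zha} studied maps that factor over Anosov and have a mixed center. Buzzi, Shi, F.~Yang, J.~Yang~\cite{BSYY} constructed reference measures on one-dimensional foliations with homogeneous growth. For classical equilibrium states and SRB measures there are finiteness theorems under conditions on the center direction, for instance~\cite{CPZ,MP,COSY}. The result closest in spirit to ours is due to Tsujii~\cite{Tsu}: generic partially hyperbolic surface endomorphisms have finitely many physical measures.

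We remove both hypotheses of~\cite{UVYY} for almost every map, and we treat H\"older potentials. Let $\beta(g,\phi)=\max_\mu\int\phi\,d\mu$. We say that $\phi$ has a \emph{gap} if
$$
P^u(g,\phi)>\beta(g,\phi).
$$
This is the analogue of the condition of Denker, Urba\'nski~\cite{DU}. It means exactly that no equilibrium $u$-state has zero $u$-entropy. Since $P^u(g,0)>0$, the zero potential always has a gap.

By a \emph{family} we mean diffeomorphisms $f_p$ of $M$, indexed by a compact cube $Q$ of any finite dimension, such that $(p,x)\mapsto f_p(x)$ is $C^1$. A single $C^1$ diffeomorphism is a family.

\begin{main}\label{t.main}
Every neighborhood of the identity in $\Diff^\infty(M)$ carries a compactly supported probability measure $\PP$ with the following property. Given any family $(f_p)_{p\in Q}$, for $\PP$-almost every $h$, every partially hyperbolic map of the form $g=f_p\circ h$ satisfies:
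\begin{enumerate}
\item every H\"older potential with a gap has finitely many ergodic equilibrium $u$-states, and each of them is exponentially mixing up to a period;
\item if $g$ factors over Anosov, then the supports of its ergodic measures of maximal $u$-entropy are pairwise disjoint, and each has finitely many connected components, all of them $u$-minimal;
\item if every strong-unstable leaf is dense, then every H\"older potential with a gap has a unique equilibrium $u$-state, and it is exponentially mixing.
\end{enumerate}
\end{main}

Thus the conclusions are prevalent, in the sense of~\cite{HSY,KH}, and in particular $C^r$-dense for every $1\le r\le\infty$. The null set depends neither on the potential nor on $p$. In this sense the exceptional maps have infinite codimension. Exceptions do exist: the product of an Anosov automorphism with the identity of the circle has uncountably many ergodic measures of maximal $u$-entropy.

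The gap cannot be dispensed with. Hence the goal in~\cite{UVYY}, read literally, fails for every notion of genericity.

\begin{main}\label{t.sharp}
There are a non-empty $C^1$-open set $\cV$ of partially hyperbolic diffeomorphisms of $\TT^4$ and a smooth function $\phi$ such that, for every $g\in\cV$, the potential $\phi$ has uncountably many ergodic equilibrium $u$-states. More precisely, for every $s\ge0$, either $s\phi$ has a gap or it has uncountably many ergodic equilibrium $u$-states.
\end{main}

We do not know whether the maps satisfying Theorem~\ref{t.main} also form a residual set. Note too that Theorem~\ref{t.main} concerns almost every map, whereas \cite[Theorem~A]{UVYY} applies to every map in its class.

The proof compares the transfer operator of $g$ with its average over one scale of the random perturbation. The average is smoothing, and the difference has mean zero. In the moments of a long product of such differences everything cancels, except for orbits that keep repeating pieces of themselves or of each other. The gap makes the weight of those orbits exponentially small.

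Several ingredients are borrowed. Centering in moment computations comes from random matrix theory (see~\cite{Bor}), and random perturbations of partially hyperbolic maps were used in~\cite{Tsu,Gos}. Repetitions are counted as in Ziv, Lempel~\cite{ZL}. Norms given by integration along leaves appear in Gou\"ezel, Liverani~\cite{GL}, and our decomposition of the operator resembles renewal theory~\cite{Sar}. Conditional measures are identified by the argument of Ledrappier~\cite{Led}.

Section~\ref{s.def} contains the definitions and two statements, Theorems~\ref{t.qc} and~\ref{t.structure}, which together imply Theorem~\ref{t.main}. Section~\ref{s.plaques} collects geometric facts, and Section~\ref{s.moment} proves the moment estimate. Theorems~\ref{t.qc}, \ref{t.structure} and~\ref{t.sharp} are proved in Sections~\ref{s.qc}, \ref{s.states} and~\ref{s.example}, respectively.

\section{Definitions and statements}\label{s.def}

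\subsection{Partial hyperbolicity and $u$-pressure}

A $C^1$ diffeomorphism $g$ is \emph{partially hyperbolic} if it has a continuous invariant splitting $TM=E^{cs}\oplus E^{uu}$, with $E^{uu}\ne0$, such that for some Riemannian metric
$$
\|Dg(x)v\|>\max\{1,\|Dg(x)|_{E^{cs}}\|\}\quad\text{for all $x$ and all unit vectors } v\in E^{uu}_x.
$$
We write $d=\dim M$ and $u=\dim E^{uu}$. The foliation tangent to $E^{uu}$ is $\cF^{uu}$, and $\cF^{uu}(x,\rho)$ is the ball of radius $\rho$ in the leaf of $x$. A compact set is \emph{$u$-saturated} if it is a union of leaves, and \emph{$u$-minimal} if, in addition, each of those leaves is dense in it.

We use the following facts from \cite{HHW} and \cite[Lemma~3.2]{Yan}. Given an ergodic measure $\mu$, there is a measurable partition $\xi$ whose atoms are uniformly bounded subsets of leaves, such that $g^{-1}\xi$ refines $\xi$ and $\xi(x)$ is a neighborhood of $x$ in its leaf for almost every $x$. We call $\xi$ \emph{subordinate}. It is obtained by cutting a finite Borel partition along local leaves and joining the forward images, so it is Borel and the refinement holds everywhere. One has $h^u_\mu(g)=H_\mu(g^{-1}\xi\mid\xi)$. The $u$-entropy is affine in $\mu$, and $h^u_\mu(g^n)=nh^u_\mu(g)$.

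For a H\"older potential $\phi$, put
$$
w_n=\exp\sum_{i=0}^{n-1}\phi\circ g^{-i},\qquad
Z_n(x,\rho)=\int_{g^n(\cF^{uu}(x,\rho))}w_n\,d\vol .
$$
The variational principle \cite[Theorem~A]{HWZ} says that, for any $\rho>0$,
\begin{equation}\label{e.vp}
P^u(g,\phi)=\sup_{x\in M}\limsup_n\frac1n\log Z_n(x,\rho).
\end{equation}
It is stated there with sums over separated subsets of leaves, which are comparable to these integrals by bounded distortion.

Extending the terminology of~\cite{BSYY}, we say that $(g,\phi)$ has \emph{homogeneous growth} if $e^{-nP^u(g,\phi)}Z_n(x,1)$ is bounded away from zero and infinity, uniformly in $x$ and $n$. The radius is immaterial. A dynamically coherent $g$ \emph{factors over Anosov} if it is semiconjugate to a hyperbolic toral automorphism by a map sending strong-unstable leaves homeomorphically to unstable leaves, and center-stable leaves to stable leaves. In that case $(g,0)$ has homogeneous growth, by the two-sided volume estimate in the proof of \cite[Lemma~3.1]{UVYY}.

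For $0<\alpha<1$, let $\|\cdot\|_\alpha$ be the supremum norm plus the $\alpha$-H\"older constant. A measure $\mu$ is \emph{exponentially mixing up to a period} if $\mu=\frac1l\sum_{j<l}g^j_*\mu_0$, where $\mu_0$ is $g^l$-invariant and, for some $C>0$ and $\theta<1$,
$$
\Big|\int a\,(b\circ g^{ln})\,d\mu_0-\int a\,d\mu_0\int b\,d\mu_0\Big|\le C\theta^n\|a\|_\alpha\|b\|_\alpha
$$
for all $a$, $b$ and $n\ge0$. By mollification, this property does not depend on $\alpha$.

\subsection{Random perturbations}

Fix a smooth metric and finitely many smooth vector fields $Y_i$ that span every tangent space. For $j\ge1$ let
$$
\rho_j=e^{-j^{1/2}},\qquad \delta_j=\epsilon_0e^{-j^{2/3}}.
$$
For each point $c$ of a maximal $\rho_j$-separated set, take a smooth function $\varphi_{j,c}$ that equals $1$ on $B(c,2\rho_j)$, is supported in $B(c,3\rho_j)$, and has $C^s$ norm $O_s(\rho_j^{-s})$ for every $s$. Define
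$$
h_t(x)=\exp_x\Big(\sum_{j,c,i}\delta_j\,t_{j,c,i}\,\varphi_{j,c}(x)Y_i(x)\Big).
$$
The coordinates $t_{j,c,i}$ are independent, with a common $C^\infty$ density supported in $[-1,1]$. We call $j$ the \emph{level} of the coordinate, and we write $(\Omega,\PP)$ for the compact space of all $t$.

The supports of a given level have bounded overlap, and $\sum_j\delta_j\rho_j^{-s}<\infty$ for every $s$. So, for small $\epsilon_0$, the map $t\mapsto h_t$ is continuous from $\Omega$ into any prescribed neighborhood of the identity in $\Diff^\infty(M)$. The measure in Theorem~\ref{t.main} is the law of $h_t$. We write $g_{p,t}=f_p\circ h_t$.

\subsection{Transfer operators}

A \emph{form} means a continuous complex $u$-form on $M$ with coefficients in the orientation bundle of $E^{uu}$. If $E^{uu}$ has an invariant orientation, this is an ordinary $u$-form. The orientation bundle is flat, so smoothness and Stokes' theorem make sense. Orientations of all $u$-planes near $E^{uu}_x$ are canonically identified. Thus forms can be integrated over submanifolds almost tangent to $E^{uu}$, and pulled back by diffeomorphisms near $g$.

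A \emph{test function} is a compactly supported $\alpha$-H\"older function $\chi$ on a leaf of $\cF^{uu}$. For a form $\eta$, put $\langle\eta,\chi\rangle=\int\chi\eta$. Let $|\eta|_*$ be the supremum of $|\langle\eta,\chi\rangle|$ over test functions whose H\"older norm and leafwise support diameter are at most $1$. Let $\cB_*$ be the completion of the space of forms, modulo those with $|\eta|_*=0$. Its elements are linear functionals on the test functions of each leaf.

Let $\phi$ be $\alpha$-H\"older. Given $N\ge1$, put
$$
G=g^N,\qquad w=e^{-NP^u(g,\phi)}w_N,\qquad \cL_b\eta=G^*(bw\eta),\qquad \cL=\cL_1 .
$$
Since $\langle\cL_b\eta,\chi\rangle=\langle\eta,bw\,(\chi\circ G^{-1})\rangle$, the operator $\cL_b$ is bounded on $\cB_*$ for every $b\in C^\alpha(M)$. We say that $(g,\phi)$ is \emph{quasi-compact} if, for some $\alpha$ and $N$, there is a Banach space $\cB$, continuously embedded in $\cB_*$, such that:
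\begin{enumerate}
\item[(Q1)] $\cL\omega\in\cB$ for every smooth form $\omega$;
\item[(Q2)] $\cL_b$ acts on $\cB$ with norm at most $C\|b\|_\alpha$;
\item[(Q3)] the essential spectral radius of $\cL$ on $\cB$ is less than $1$.
\end{enumerate}

\begin{main}\label{t.qc}
Let $(f_p)_{p\in Q}$ be a family. For almost every $t$, the pair $(g_{p,t},\phi)$ is quasi-compact whenever $g_{p,t}$ is partially hyperbolic and $\phi$ is a H\"older potential with a gap.
\end{main}

\begin{main}\label{t.structure}
Let $(g,\phi)$ be quasi-compact. Then there are finitely many ergodic equilibrium $u$-states, and each is exponentially mixing up to a period.

Suppose in addition that $(g,\phi)$ has homogeneous growth, or that every leaf of $\cF^{uu}$ is dense. Then the supports are pairwise disjoint, and each has finitely many connected components, all of them $u$-minimal. In the second case the equilibrium $u$-state is unique and has period $1$.
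\end{main}

\section{Plaques}\label{s.plaques}

Fix a partially hyperbolic diffeomorphism, a smooth adapted metric, and a thin cone field $\cC$ around $E^{uu}$. On a small $C^1$-neighborhood $\cU$, every map $g$ is partially hyperbolic, preserves $\cC$, and expands its vectors by a factor $\sigma>1$. Moreover $g$ and $g^{-1}$ are $L$-Lipschitz, for some $L\ge2$. For each $u$, countably many such sets $\cU$ cover all the partially hyperbolic maps. We fix one of them.

Take $0<r\ll R\ll1$. A \emph{plaque} with \emph{center} $x$ is an intrinsic ball $D=V(x,R)$ that is relatively compact in a $u$-dimensional $C^1$ submanifold $V$ tangent to $\cC$. We write $D(\rho)=V(x,\rho)$, and we call $D^\circ=D(r)$ the \emph{core}. The \emph{strong-unstable plaques} of $g$ are $W(x)=\cF^{uu}(x,R)$. The following properties are standard.
\begin{enumerate}
\item[(P1)] Plaques are graphs of small slope in exponential charts. The intrinsic distance to the center is at most twice the ambient distance.
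\item[(P2)] If $G$ is a composition of maps in $\cU$ and $y\in D(10r)$, then $G(D)$ contains a plaque centered at $G(y)$. When $y$ is the center of $D$, we denote it by $G[D]$.
\item[(P3)] Apply a sequence of maps in $\cU$ to two points of $D(10r)$. If the ambient distance between the images never exceeds $10r$, then the intrinsic distance never exceeds $20r$.
\item[(P4)] There is $\lambda\in(1/L,1)$ such that $g^n[D]$ is $O(\lambda^n)$-close to $W(g^nx)$ in the $C^0$ distance, for all $g\in\cU$ and all plaques $D$ with center $x$. For fixed $g$ their $C^1$ distance tends to zero, uniformly in $D$.
\end{enumerate}
Here plaques are compared as graphs over a common ball of radius $4r$. Property (P3) follows by induction from (P1) and (P2), since $20Lr<R$. Property (P4) is the contraction of the graph transform and of the cone field~\cite{HPS}.

Let $G$ be a composition of $N$ maps in $\cU$. Choose a maximal $r$-separated subset of $G(D^\circ)$ for the intrinsic metric of $G(D)$. The plaques of $G(D)$ centered at these points are the \emph{children} of $D$. Their cores cover $G(D^\circ)$. For a positive function $v$, let
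$$
\Sigma(D,G,v)=\sup\ \sum_{D'\text{ child}}\ \sup_{D'^\circ}v,
$$
where the first supremum is over the choices of children. By (P3) and a volume count, there is $C_0\ge1$, independent of $N$, such that:
\begin{enumerate}
\item[(P5)] Given $x_0,\dots,x_N\in M$, consider the points $y\in D^\circ$ whose successive images, including $y$, lie within $2r$ of $x_0,\dots,x_N$. At most $C_0$ children have a core containing $G(y)$ for such a $y$.
\end{enumerate}

Given compositions $G_1,\dots,G_k$, a \emph{branch} is a sequence $D=D_0,D_1,\dots,D_k$ in which $D_i$ is a child of $D_{i-1}$ for $G_i$. Its \emph{weight} is $\prod_{i=1}^k\sup_{D_i^\circ}v$. Every $y\in D^\circ$ \emph{follows} some branch, meaning that $G_i\cdots G_1(y)\in D_i^\circ$ for all $i$. Cores have bounded volume. So, by a change of variables,
\begin{equation}\label{e.branch}
\int_{\{y\text{ following a given branch}\}}\prod_{i=1}^kv(G_i\cdots G_1y)\,\operatorname{Jac}(G_k\cdots G_1|_D)\,d\vol\le C\cdot\text{weight}.
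\end{equation}

\begin{lemma}\label{l.growth}
Let $g\in\cU$, let $\phi$ be H\"older, and let $\epsilon>0$. Write $P=P^u(g,\phi)$ and $\beta=\beta(g,\phi)$. For every large $N$,
$$
\sup w_N\le e^{N(\beta+\epsilon)}\quad\text{and}\quad\Sigma(D,G,w_N)\le e^{N(P+\epsilon)}
$$
for every plaque $D$ and every composition $G$ of $N$ maps in a $C^1$-neighborhood of $g$, which may depend on $N$.
\end{lemma}

\begin{proof}
The first bound holds because limits of empirical measures are invariant.

By backward contraction, $w_n$ has uniformly bounded distortion on intrinsic balls of radius $2r$ in $g^n(D)$. The balls of radius $r/2$ around the centers of the children are disjoint. Hence, with $K$ independent of $n$ and $D$,
\begin{equation}\label{e.compare}
\Sigma(D,g^n,w_n)\le KI_n(D),\qquad\text{where } I_n(D)=\int_{g^n(D(2r))}w_n\,d\vol .
\end{equation}
Put $P'=P+\epsilon/2$. By \eqref{e.vp}, each $x$ has an $m\ge1$ with $KZ_m(x,3r)<e^{mP'}$. Then $\Sigma(D,g^m,w_m)\le e^{mP'}$ for all plaques $D$ that are $C^1$-close to $W(x)$. By compactness and (P4), there are $n_0$ and $m_0$ such that every plaque of the form $g^{n_0}[D]$ satisfies this inequality for some $m\le m_0$.

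The children of such a plaque $D'$ have the same form. Induction on $n$ therefore gives $\int_{g^n(D'^\circ)}w_n\le Ce^{nP'}$ for all of them. For any plaque $D$, the set $g^{n_0+1}(D(2r))$ is covered by a bounded number of their cores. So $I_n(D)\le C'e^{nP'}$ for all $D$ and $n$.

Finally, if $G\circ g^{-N}$ is sufficiently $C^1$-close to the identity, the proof of \eqref{e.compare} gives $\Sigma(D,G,w_N)\le K'I_N(D)$, with $K'$ independent of $N$. The second bound follows for large $N$.
\end{proof}

We also need a finite-dimensional supply of plaques. Before choosing $R$, fix a finite smooth atlas. Its charts are taken so small that each contains finitely many constant $u$-planes that lie in $\cC$ and whose $u$-vectors span $\bigwedge^u\RR^d$. Fix compact subsets of the charts whose interiors cover $M$. A plaque is \emph{flat} if it is parallel to one of these planes and centered in the corresponding compact set.

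Let $\chi_x:M\to[0,1]$ be smooth functions, depending smoothly on $x$, equal to $1$ on $B(x,r/4)$ and supported in $B(x,r/3)$. For a plaque $D$ with center $x$, put
$$
|\eta|_D=\sup\Big\{\Big|\int_D\chi_xv\,\eta\Big|:\ v\in C^\alpha(M),\ \|v\|_\alpha\le1\Big\}.
$$
By partitions of unity and extension of H\"older functions, $|\eta|_*$ is equivalent to $\sup_x|\eta|_{W(x)}$.

\section{A moment estimate}\label{s.moment}

\subsection{Resampling}

Fix a family $(f_p)_{p\in Q}$. Consider the following \emph{data}:
\begin{itemize}
\item a set $\cU$ as above, integers $N,k_0\ge1$, and rational numbers $\alpha\in(0,1)$ and $\Lambda>0$;
\item a function $\bar w$ from a fixed countable $C^1$-dense set of smooth positive functions;
\item a rational box $Q_0\subset Q$, and a set $\Omega_0\subset\Omega$ defined by restricting the coordinates of level at most $k_0$ to rational intervals.
\end{itemize}
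We require that $g_{p,t}\in\cU$ for all $(p,t)\in Q_0\times\Omega_0$, and that
\begin{equation}\label{e.data}
\Sigma(D,G,\bar w)\le\Lambda,\qquad \vartheta:=\frac{C_0\sup\bar w}{\Lambda}<1,
\end{equation}
for every plaque $D$ and every composition $G$ of $N$ of these maps. There are countably many choices of data. We fix one until the end of Subsection~\ref{ss.space}.

For $(p,t)\in Q_0\times\Omega_0$ and $g=g_{p,t}$, put
$$
\cM(v)\eta=(g^N)^*(\bar wv\eta).
$$
Let $t[j,s]$ be obtained from $t$ by replacing the coordinates of level $k_0+j$ with $s$. It still belongs to $\Omega_0$. Averaging over $s$, with the law of those coordinates, define
$$
S_j\eta=\int g_{p,t[j,s]}^*(g^*)^{-1}\eta\,d\PP(s).
$$
Thus $S_j\cM(v)$ is the average of $\cM(v)$ when the first of the $N$ maps is resampled at level $k_0+j$. Finally, define $T_1(v)=\cM(v)$ and
\begin{equation}\label{e.T}
T_{k+1}(v,v_1,\dots,v_k)=\cM(v)(I-S_k)T_k(v_1,\dots,v_k).
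\end{equation}

\begin{lemma}\label{l.smooth}
For every form $\eta$, the form $S_j\eta$ is $C^1$, and
$$
\|S_j\eta\|_{C^1}\le e^{Cj^{2/3}}\sup_{D\text{ flat}}|\eta|_D,
$$
where $C$ depends only on the data.
\end{lemma}

\begin{proof}
The map $g^{-1}\circ g_{p,t[j,s]}=h_t^{-1}\circ h_{t[j,s]}$ is smooth, with uniformly bounded derivatives. Put $\delta=\delta_{k_0+j}$. Near any given point, some $\varphi_{k_0+j,c}$ equals $1$, and $d$ of the fields $Y_i$ form a uniformly non-degenerate frame $Y(x)$. Freeze all coordinates except the corresponding ones, $s'\in\RR^d$, and let $Y^0$ be the sum of the frozen terms in the vector field. The equation $y=h_t^{-1}h_{t[j,s]}(x)$ is solved by
$$
s'(x,y)=\delta^{-1}Y(x)^{-1}\big(\exp_x^{-1}h_t(y)-Y^0(x)\big).
$$
Change variables from $s'$ to $y$, and then average over the other coordinates of $s$. The density of $s'$ is smooth and compactly supported. So $S_j\eta(x)=\int_MK(x,y)\eta(y)\,dy$ for a smooth kernel with $\|K\|_{C^2}\le C\delta^{-d-2}$.

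Now let $\Xi$ be a $C^1$ section of the bundle dual to forms. Cut it by a fine partition of unity, and expand each piece in the constant $u$-vectors of a chart. Fubini's theorem gives
$$
\Big|\int_M\Xi(y)\eta(y)\,dy\Big|\le C\|\Xi\|_{C^1}\sup_{D\text{ flat}}|\eta|_D.
$$
Apply this to the components of $K(x,\cdot)$ and $\partial_xK(x,\cdot)$.
\end{proof}

\subsection{Cancellation and repetitions}

Fix a finite set of smooth real forms that span every fiber, and call them \emph{basic}.

\begin{proposition}\label{p.moment}
Let $A\ge1$ and let $q\ge2$ be even. The following holds for all $k$ larger than a constant depending on $A$, $q$ and the data. Take $p\in Q_0$, an integer $0\le n\le Ak$, a flat plaque $D$ with center $z$, a basic form $\omega$, and continuous functions $v_0,\dots,v_k:M\to[-1,1]$. With $g=g_{p,t}$, put
$$
F(t)=\int_{g^n[D]}\chi_{g^nz}\,v_0\,T_k(v_1,\dots,v_k)\omega .
$$
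Then $\int_{\Omega_0}F^q\,d\PP\le(3\Lambda\vartheta^{1/3})^{qk}$.
\end{proposition}

\begin{proof}
\emph{Step 1: paths.} Let $s=(s_1,\dots,s_{k-1})$, where $s_i$ is an independent copy of the coordinates of level $k_0+k-i$. Let $\iota\in\{0,1\}^{k-1}$. To each $y\in D$ associate the \emph{path} $(y_\tau)_{-n\le\tau\le kN}$ with $y_{-n}=y$ and $y_{\tau+1}=g(y_\tau)$, except that at time $\tau=iN$ we use $g_{p,t[k-i,s_i]}$ instead of $g$ if $\iota_i=1$. Let $y^0_\tau=g^{n+\tau}(z)$. Expanding \eqref{e.T} gives
$$
F(t)=\sum_\iota(-1)^{|\iota|}\int\!\!\int_DH(t,y,s,\iota)\,d\vol(y)\,d\PP(s).
$$
Here $H$ is the product of three factors:
\begin{itemize}
\item the indicator of the condition $\dist(y_\tau,y^0_\tau)<r$ for all $-n\le\tau\le0$;
\item the number $(\chi_{y^0_0}v_0)(y_0)\prod_{i=1}^k(\bar wv_i)(y_{iN})$;
\item the density on $D$ of the pull-back of $\omega$ by $y\mapsto y_{kN}$.
\end{itemize}
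Indeed, by (P1), (P3) and backward contraction, on the support of the cutoff the indicator selects exactly the points with $y_0\in g^n[D]$. Such points lie in the core. Note that $H$ depends only on the germs of the maps used along the path and along $y^0$.

Consequently, $\int F^q$ is an integral over \emph{configurations} $(t,(y^a,s^a,\iota^a)_{1\le a\le q})$. Each configuration determines points $y^a_\tau$ for $0\le a\le q$ and $-n\le\tau\le kN$. We order the indices $(a,\tau)$ lexicographically.

\smallskip
\emph{Step 2: cancellation.} A \emph{mark} is an index $(a,iN)$ with $a\ge1$ and $1\le i\le k-1$. Consider the functions $\varphi_{k_0+k-i,c}$ whose supports contain $y^a_{iN}$. A \emph{partner} of the mark is any other index whose point lies in one of those supports. The mark is \emph{free} if it has no partner.

Suppose that a configuration has a free mark, and take the first one. Exchange, between $t$ and $s^a_i$, the coordinates attached to the functions just considered, and replace $\iota^a_i$ with $1-\iota^a_i$. The germ of the map used at the mark is unchanged. So are the germs used at all the other indices, since their points lie outside the supports involved. Therefore all the paths, all the factors $H$ and the set of free marks are unchanged, while the sign is reversed.

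This operation is an involution. Split the configurations according to the first free mark and the set of exchanged coordinates. Each of the finitely many pieces is invariant, and on it the operation exchanges a fixed set of independent, identically distributed coordinates. Their level exceeds $k_0$, so they are not restricted by $\Omega_0$. Hence the operation preserves the measure, and the configurations with a free mark contribute zero.

From now on we consider configurations with no free mark and with all factors $H$ non-zero.

\smallskip
\emph{Step 3: repetitions.} Put $m=\lfloor k^{1/4}\rfloor$ and $\ell=mN$. Let $\tau_*$ be the largest multiple of $\ell$ not exceeding $(k-2k^{2/3})N$. A \emph{window} is a mark $(a,\tau)$ with $\tau\in\{\ell,2\ell,\dots,\tau_*\}$. There are $(1-o(1))qk/m$ windows. A window is \emph{old} if there is an index $(a',\tau')<(a,\tau)$, with $\tau'+\ell\le kN$, such that
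\begin{equation}\label{e.old}
\dist(y^a_{\tau+i},y^{a'}_{\tau'+i})\le r/\ell\quad\text{for }0\le i\le\ell .
\end{equation}
We call $(a',\tau')$ a \emph{witness}. The other windows are \emph{new}. We claim that at least $qk/(3m)$ windows are old.

Marks up to time $\tau_*+2\ell$ have level at least $k^{2/3}$. So each window is within $O(e^{-k^{1/3}})$ of its partners, and up to that time every path is an $O(e^{-k^{1/3}})$-pseudo-orbit of $g$. Say that two points are \emph{close} if their distance is at most $e^{-k^{1/3}+O(\ell)}$. Within this time range, closeness persists for $O(\ell)$ steps forwards or backwards. For large $k$, close points are within $r/\ell$ of each other.

Choose a partner $(a',\tau')$ for each new window $(a,\tau)$. If two windows have a common partner, their points are close and the later window is old. So at most $O(k^{2/3})$ new windows have $\tau'\in(-k^{2/3},0]$ or $\tau'>\tau_*$. Discard them.

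If $\tau'\le-k^{2/3}$, then $\dist(y^{a'}_{\tau'},y^0_{\tau'})\le r\sigma^{\tau'}$ by backward contraction. Then $(0,\tau')$ would be a witness, which is impossible. Thus the remaining new windows have $0<\tau'\le\tau_*$. They also have $(a',\tau')>(a,\tau)$, for otherwise the partner would be a witness.

Let $\tau'+i$, with $0\le i<\ell$, be the first multiple of $\ell$ not less than $\tau'$. The window $(a',\tau'+i)$ is old, with witness $(a,\tau+i)$. This assignment of an old window to each remaining new window is injective. Indeed, suppose that $(a_1,\tau_1)<(a_2,\tau_2)$ are assigned the same one. Then $y^{a_1}_{\tau_1+i_1}$ and $y^{a_2}_{\tau_2+i_2}$ are close, for some $0\le i_1,i_2<\ell$. Going back $i_2$ steps, we see that $(a_1,\tau_1+i_1-i_2)$ is a witness for $(a_2,\tau_2)$, a contradiction.

So the number of new windows exceeds the number of old ones by at most $O(k^{2/3})=o(k/m)$. This proves the claim.

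\smallskip
\emph{Step 4: the weight of repetitions.} Fix $t$ and all the $s^a$ and $\iota^a$. This fixes, for each $a\ge1$, a sequence of $k$ compositions of $N$ maps, and hence a tree of branches rooted at $g^n[D]$. We use the weights defined by $\bar w$.

A \emph{scheme} is a set of at least $qk/(3m)$ windows, with an earlier index assigned to each as its witness. The number of schemes is at most $(Ck)^{qk/m}=e^{o(k)}$. Fix one. By \eqref{e.branch}, it suffices to bound the total weight of the $q$-tuples of branches followed by paths that satisfy \eqref{e.old} for this scheme.

Choose the branches one child at a time, first for $a=1$, then for $a=2$, and so on. By \eqref{e.data}, summing over one choice costs a factor at most $\Lambda$. Suppose that we have reached a window $(a,\tau)$ of the scheme. By backward contraction, the choices already made locate, to within $r$, every point whose index is at most $(a,\tau)$.

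By \eqref{e.old}, they also locate $y^a_\tau,\dots,y^a_{\tau+\ell}$ to within $2r$. If the witness segment overlaps the window, this follows by applying \eqref{e.old} at most $\ell$ times. So, by (P5), each of the next $m$ choices costs a factor at most $C_0\sup\bar w=\vartheta\Lambda$.

The total weight for one scheme is therefore at most $\Lambda^{qk}\vartheta^{qk/3}$. Summing over the schemes and the $\iota^a$, and integrating over $t$ and the $s^a$, we obtain
$$
\int_{\Omega_0}F^q\,d\PP\le C^qe^{o(k)}\,2^{qk}\Lambda^{qk}\vartheta^{qk/3}.
$$
This gives the proposition.
\end{proof}

\section{Proof of Theorem~\ref{t.qc}}\label{s.qc}

\subsection{Almost sure estimates}

We now make the estimate uniform in the parameter, the plaque and the H\"older weights.

\begin{proposition}\label{p.sure}
There is $C_1$, depending only on $\cU$ and $\alpha$, such that
$$
\kappa=C_1\Lambda\vartheta^{\alpha/(12d)}
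$$
has the following property. For almost every $t\in\Omega_0$ there is $C(t)$ such that
$$
|T_k(v_1,\dots,v_k)\omega|_D\le C(t)\,\kappa^k\,\|\omega\|_\alpha\prod_{i=1}^k\|v_i\|_\alpha
$$
for all $p\in Q_0$, all $k\ge1$, all $\alpha$-H\"older $v_i$ and $\omega$, and every plaque $D$ that is flat or strong-unstable for $g_{p,t}$.
\end{proposition}

\begin{proof}
Expanding $\omega$ in basic forms and absorbing the coefficients into $v_k$, we may assume that $\omega$ is basic. With $x$ the center of $D$, we must bound the multilinear expression
$$
I(v_0,\dots,v_k)=\int_D\chi_xv_0\,T_k(v_1,\dots,v_k)\omega .
$$
By \eqref{e.branch} and \eqref{e.data},
\begin{equation}\label{e.trivial}
|I(v_0,\dots,v_k)|\le C(2\Lambda)^k\prod_i\|v_i\|_\infty .
\end{equation}
In particular, it suffices to consider large $k$.

\smallskip
\emph{Step 1: a dyadic expansion.} For $j\ge0$, let $(\pi_{j,c})_c$ be a smooth partition of unity with bounded overlap, with $\pi_{j,c}$ supported in $B(c,2^{-j})$ and of $C^1$ norm $O(2^j)$. The functions $\sum_cv(c)\pi_{j,c}$ converge uniformly to $v$. Their successive differences are
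$$
\sum_{c,c'}\big(v(c)-v(c')\big)\pi_{j,c}\,\pi_{j-1,c'}.
$$
Let $\cE_0=\{\pi_{0,c}\}$, and for $j\ge1$ let $\cE_j$ be the set of non-zero products $\pi_{j,c}\pi_{j-1,c'}$. Then $\#\cE_j\le C2^{dj}$, and every $v$ with $\|v\|_\alpha\le1$ can be written as
\begin{equation}\label{e.dyadic}
v=\sum_{j\ge0}2^{-\alpha j}v^{(j)},\qquad\|v^{(j)}\|_\infty\le C,
\end{equation}
where $v^{(j)}$ is a linear combination of $\cE_j$ with coefficients bounded by $C$.

Define $\gamma>0$ by $2^{d\gamma}=\vartheta^{-1/6}$. A tuple in $\cE_{j_0}\times\dots\times\cE_{j_k}$ is \emph{simple} if $j_0+\dots+j_k\le\gamma k$. There are $e^{O(k)}$ simple tuples.

\smallskip
\emph{Step 2: simple tuples.} Let $A$ be a large integer, and put $n=Ak$. Take $L^{-2n}$-dense finite subsets of $Q_0$ and of each family of parallel flat plaques, with $e^{O(k)}$ elements. Consider the variables $F$ of Proposition~\ref{p.moment} for these parameters and plaques, with $0$ or $n$ initial iterates, for all simple tuples and all basic forms.

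Their number is $e^{O(k)}$, with a constant independent of $q$. For each of them, the event $|F|>(6\Lambda\vartheta^{1/3})^k$ has probability at most $2^{-qk}$. Choose $q$ large. By Borel--Cantelli, for almost every $t\in\Omega_0$ none of these events occurs once $k$ is large.

Now take any $p\in Q_0$, put $g=g_{p,t}$, and let $D=W(x)$. Let $D_1$ be a flat plaque centered at $g^{-n}(x)$. Let $p'$ and $D_2$ be the elements of the finite sets nearest to $p$ and $D_1$, and put $g'=g_{p',t}$. The orbits under $g$ and $g'$ of corresponding points of $D_1$ and $D_2$ remain within $O(L^{-n})$ for $n$ steps. By (P3) and (P4), the plaque $D'=g'^n[D_2]$ is $O(\lambda^n)$-close to $D$. If instead $D$ is flat, let $D'$ be the nearest plaque in the finite set. In both cases, let $I'$ be the expression $I$ computed for $p'$ and $D'$.

We claim that, for simple tuples,
\begin{equation}\label{e.stokes}
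|I-I'|\le e^{C_2k}\lambda^n,
\end{equation}
where $C_2$ depends on the data but not on the large integer $A$. Changing the center of the cutoff has an effect of this size, by \eqref{e.trivial}. After that change, $I$ and $I'$ are corresponding signed sums of $2^{k-1}$ averages of integrals $\int\Phi^*\Theta$ and $\int\Phi'^*\Theta$. Here $\Phi$ and $\Phi'$ are $C^1$ maps from a ball of $\RR^u$ to $M^{k+1}$, which record the points $(y_0,y_N,\dots,y_{kN})$ of a path, and
$$
\Theta=(\chi_xv_0)(y_0)\prod_{i=1}^k(\bar wv_i)(y_{iN})\ \omega(y_{kN}).
$$
The norms $\|\Theta\|_{C^1}$, $\|D\Phi\|$ and $\|D\Phi'\|$ are $e^{O(k)}$, and $\dist(\Phi,\Phi')\le e^{O(k)}\lambda^n$. Apply Stokes' theorem to the geodesic homotopy from $\Phi$ to $\Phi'$. The cutoff vanishes on the lateral boundary, and \eqref{e.stokes} follows.

Fix $A$ so large that $e^{C_2}\lambda^A\le\Lambda\vartheta^{1/3}$. We conclude that, for almost every $t$ and all large $k$,
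\begin{equation}\label{e.simple}
|I|\le(7\Lambda\vartheta^{1/3})^k\quad\text{for all $p$, all $D$ and all simple tuples.}
\end{equation}

\smallskip
\emph{Step 3: H\"older tuples.} Let $\|v_i\|_\alpha\le1$ for all $i$. Expand each $v_i$ by \eqref{e.dyadic}, and consider the term with indices $j_0,\dots,j_k$. Put $J=\sum j_i$. If $J\le\gamma k$, then \eqref{e.simple} bounds this term by
$$
C^k2^{-\alpha J}2^{d\gamma k}(7\Lambda\vartheta^{1/3})^k=2^{-\alpha J}(7C\Lambda\vartheta^{1/6})^k.
$$
If $J>\gamma k$, then \eqref{e.trivial} bounds it by
$$
C^k2^{-\alpha J}(2\Lambda)^k\le2^{-\alpha J/2}\big(2C\Lambda\vartheta^{\alpha/(12d)}\big)^k .
$$
In both bounds $C$ depends only on $\cU$ and $\alpha$. The sum of $2^{-\alpha J/2}$ over all indices is $(1-2^{-\alpha/2})^{-k-1}$. This proves the proposition.
\end{proof}

\subsection{The Banach space}\label{ss.space}

Fix $t$ as in Proposition~\ref{p.sure}, and $p\in Q_0$. An \emph{atom} is a form
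$$
\eta=(2\kappa)^{-k}T_k(v_1,\dots,v_k)\omega,\qquad k\ge1,\quad\|v_i\|_\alpha\le1,\quad\|\omega\|_\alpha\le1.
$$
The atoms are bounded in $\cB_*$. Let $\cB\subset\cB_*$ consist of the sums $\sum c_i\eta_i$ of atoms with $\sum|c_i|<\infty$, normed by the infimum of $\sum|c_i|$. It is the quotient of an $\ell^1$ space by a closed subspace, hence a Banach space.

\begin{lemma}\label{l.ess}
If $\|v\|_\alpha\le1$, then $\cM(v)$ acts on $\cB$ with norm bounded independently of $v$, and with essential spectral radius at most $2\kappa$. It maps $\alpha$-H\"older forms boundedly into $\cB$.
\end{lemma}

\begin{proof}
The last assertion is the case $k=1$ of the definition of atoms. For an atom $\eta$ as above, \eqref{e.T} gives
$$
\cM(v)\eta=2\kappa\,\eta'+\cM(v)S_k\eta,
$$
where $\eta'$ is an atom. By Lemma~\ref{l.smooth} and Proposition~\ref{p.sure}, we have $\|S_k\eta\|_{C^1}\le C(t)e^{Ck^{2/3}}2^{-k}$, which is bounded.

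Bounded sets in $C^1$ are precompact in $C^\alpha$. So $\cM(v)$ sends the open unit ball of $\cB$ into the sum of the ball of radius $2\kappa$ and a precompact set, which is bounded independently of $v$. By Nussbaum's formula~\cite{Nus}, the essential spectral radius of an operator is at most the Hausdorff measure of non-compactness of the image of the unit ball. The lemma follows.
\end{proof}

\subsection{Choice of the data}

Almost every $t$ satisfies Proposition~\ref{p.sure} for all choices of data with $t\in\Omega_0$. Fix such a $t$. Suppose that $g=g_{p,t}$ is partially hyperbolic and that $\phi$ is H\"older, with $P=P^u(g,\phi)$ larger than $\beta=\beta(g,\phi)$.

Choose $\cU\ni g$ and a rational $\alpha$ less than the H\"older exponent of $\phi$. Put $c=\alpha/(12d)$ and $\epsilon=c(P-\beta)/2$. For large $N$, choose $\bar w$ and $\Lambda$ with
$$
\bar w\le2w_N,\qquad\|w_N/\bar w\|_\alpha\le2,\qquad 2\le\Lambda e^{-N(P+\epsilon)}\le3 .
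$$
By Lemma~\ref{l.growth}, we have $\vartheta\le C_0e^{-N(P-\beta)}<1$. The same lemma gives \eqref{e.data} on a small enough box $Q_0\times\Omega_0$ containing $(p,t)$, with $k_0$ large. Moreover,
$$
\kappa\le3C_0C_1e^{N(P-\epsilon)}.
$$
As $C_0$ and $C_1$ do not depend on $N$, we may assume that $4\kappa<e^{NP}$.

Now $\cL_b=e^{-NP}\cM(bw_N/\bar w)$. So Lemma~\ref{l.ess} gives (Q1) and (Q2), and it bounds the essential spectral radius of $\cL$ by $4\kappa e^{-NP}<1$. Theorem~\ref{t.qc} is proved.

\section{Proof of Theorem~\ref{t.structure}}\label{s.states}

Let $(g,\phi)$ be quasi-compact. By (Q3), the spectrum of $\cL$ in $\{|\zeta|\ge1\}$ consists of finitely many eigenvalues, whose spectral projections $\Pi_\zeta$ have finite rank. For some $\theta<1$, the power $\cL^n$ is $O(\theta^n)$ plus a sum of terms $\zeta^n$ times a polynomial in $n$ with constant term $\Pi_\zeta$. A scalar sum of such terms is bounded only if the polynomials are constant, and zero for $|\zeta|>1$. Therefore, if $\Psi\in\cB^*$ and $\eta\in\cB$ are such that $\Psi(\cL^n\eta)$ is bounded, then
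\begin{equation}\label{e.expansion}
\Psi(\cL^n\eta)=\sum_{|\zeta|=1}\zeta^n\,\Psi(\Pi_\zeta\eta)+O\big(\theta^n\|\Psi\|\,\|\eta\|\big).
\end{equation}

We regard $\chi_x$ as a test function by restricting it to $W(x)$. For $\eta\in\cB_*$ and $v\in C^\alpha(M)$, the function $x\mapsto\langle\eta,v\chi_x\rangle$ is continuous, being a uniform limit of such functions for forms. In particular, the union of the leaves on which $\eta$ vanishes is closed. If $\eta$ is non-negative on a leaf, it is a Radon measure on that leaf.

By a \emph{component of order $l$} we mean an ergodic component, for $G^l$, of an ergodic equilibrium $u$-state of $g$. Such a measure $\mu$ satisfies
\begin{equation}\label{e.component}
h^u_\mu(G^l)+\int\sum_{j<l}\log w\circ G^{-j}\,d\mu=0 .
\end{equation}

\subsection{Reference measures}

For $x$ and $y$ in the same leaf, let
$$
J(x,y)=\prod_{j\ge0}\frac{w(G^{-j}y)}{w(G^{-j}x)}.
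$$
The product converges, and it is bounded above and below when the leafwise distance is bounded.

\begin{lemma}\label{l.led}
Let $X$ be compact, $G$-invariant and $u$-saturated. Let $\nu\in\cB_*$ be non-negative on $X$, with $\cL\nu\le\nu$ on $X$. Let $\mu$ be a component of order $l$ carried by $X$, such that $\nu$ is non-zero on the leaf of $\mu$-almost every point. Let $\xi$ be a subordinate partition for $(G^l,\mu)$. Then, for $\mu$-almost every $x$:
\begin{enumerate}
\item $\nu$ gives positive mass to every neighborhood of $x$ in its leaf;
\item $\cL^l\nu=\nu$ on some such neighborhood;
\item the conditional measure $\mu_x$ on $\xi(x)$ is proportional to $J(x,\cdot)\,\nu|_{\xi(x)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $G$ and $\cL$ with their $l$-th powers does not change $J$, so we take $l=1$.

For some $\rho$, the set of $x$ with $\nu(\cF^{uu}(x,\rho))>0$ has positive measure. Almost every orbit visits it infinitely often. If $V$ is a leafwise neighborhood of $x$, then $G^n(V)\supset\cF^{uu}(G^nx,\rho)$ for large $n$. So $\nu(V)\ge(\cL^n\nu)(V)>0$ for a suitable $n$. This is (1).

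Hence $Z(x)=\int_{\xi(x)}J(x,y)\,d\nu(y)$ is positive and finite. The probability $\nu_x=Z(x)^{-1}J(x,\cdot)\nu|_{\xi(x)}$ depends only on the atom $\xi(x)$. Put $\xi'=G^{-1}\xi$. From $\nu\ge\cL\nu$ and the identity $J(x,G^{-1}y)w(y)=w(Gx)J(Gx,y)$ we get
\begin{equation}\label{e.jac}
1\ge\nu_x(\xi'(x))\ge w(Gx)\frac{Z(Gx)}{Z(x)} .
\end{equation}
The coboundary $\log Z\circ G-\log Z$ is thus bounded above. By Birkhoff's theorem and recurrence, its integral is zero. Using \eqref{e.component}, we find
$$
-\int\log\nu_x(\xi'(x))\,d\mu\le-\int\log w\,d\mu=h^u_\mu(G)=-\int\log\mu_x(\xi'(x))\,d\mu .
$$
Jensen's inequality on each atom of $\xi$ gives the opposite inequality, with equality only if $\mu_x$ and $\nu_x$ agree on the atoms of $\xi'$. So they do agree, and the second inequality in \eqref{e.jac} is an equality almost everywhere. The latter forces $\cL\nu=\nu$ on $\xi'(x)$, which is (2).

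The same argument for $G^n$ shows that $\mu_x$ and $\nu_x$ agree on the atoms of $G^{-n}\xi$. Their diameters tend to zero, so $\mu_x=\nu_x$.
\end{proof}

\begin{proposition}\label{p.strata}
There are compact, $G$-invariant, $u$-saturated sets $X_0\subset\dots\subset X_e=M$, with $e\ge1$ and $X_{e-1}\ne M$, and elements $\nu_1,\dots,\nu_e\in\cB$, such that $\cL\nu_i=\nu_i\ge0$ on $X_i$. Every component is carried by some $X_i\setminus X_{i-1}$ with $i\ge1$, and it satisfies the conclusions of Lemma~\ref{l.led} with $\nu=\nu_i$.
\end{proposition}

\begin{proof}
Let $\omega$ be a smooth form that is positive on $E^{uu}$, and put $\eta_0=\cL\omega\in\cB$. Near $z=1$ there is a Laurent expansion
$$
(z-\cL)^{-1}\eta_0=\sum_{i\le e}\nu_i\,(z-1)^{-i},
$$
where $e\ge0$ is the order of the pole. Set $\nu_{e+1}=0$. Comparing coefficients,
\begin{equation}\label{e.laurent}
\cL\nu_i=\nu_i+\nu_{i+1}\quad(i\ge1),\qquad\cL\nu_0=\nu_0+\nu_1-\eta_0 .
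\end{equation}
For $0\le i\le e$, let $X_i$ be the union of the leaves on which $\nu_j$ vanishes for all $j>i$. These sets are compact. They are invariant by \eqref{e.laurent} and downward induction.

By \eqref{e.vp}, the series $\sum_nz^{-n-1}\langle\cL^n\eta_0,\chi\rangle$ converges for $|z|>1$. By analytic continuation it equals $\langle(z-\cL)^{-1}\eta_0,\chi\rangle$ there, away from the poles. It is non-negative when $z>1$ and $\chi\ge0$. Multiplying by $(z-1)^i$ and letting $z\downarrow1$, we see that $\nu_i\ge0$ on $X_i$.

On $X_0$ we have $\nu_0-\cL\nu_0=\eta_0$, which is positive on every open subset of a leaf. By Lemma~\ref{l.led}(2), no component is carried by $X_0$. Equilibrium $u$-states exist, so $e\ge1$, and $X_{e-1}\neq M$ because $\nu_e\ne0$. By ergodicity, each component is carried by some $X_i\setminus X_{i-1}$. On every leaf of this set $\nu_i$ is non-zero, so Lemma~\ref{l.led} applies.
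\end{proof}

\subsection{Finiteness and exponential mixing}

Let $\mu$ be a component of order $l$, carried by $X_i\setminus X_{i-1}$, and put $\nu=\nu_i$. By Lemma~\ref{l.led}, there is a test function $\chi\ge0$ on a leaf in $X_i$ such that $\chi\nu$ is a probability, and $\chi\nu$-almost every point is generic for $(G^l,\mu)$. Define $\Psi_\mu\in\cB^*$ by
$$
\Psi_\mu(\eta)=\sum_{\zeta^l=1}\langle\Pi_\zeta\cL^{l-1}\eta,\chi\rangle .
$$

Suppose that $\eta\in\cB$ equals $(b\circ G)\nu$ on $X_i$, with $b$ continuous. Then $\cL^{n-1}\eta=(b\circ G^n)\nu$ on $X_i$, so $\langle\cL^{n-1}\eta,\chi\rangle$ is bounded. Take Ces\`aro averages along the multiples of $l$. By \eqref{e.expansion} and dominated convergence, $\Psi_\mu(\eta)=\int b\,d\mu$. In particular, for $a,b\in C^\alpha(M)$ and $n\ge1$,
\begin{equation}\label{e.rep}
\int b\,d\mu=\Psi_\mu(\cL_b\nu),\qquad
\int a\,(b\circ G^n)\,d\mu=\Psi_\mu(\cL_a\cL^{n-1}\cL_b\nu).
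\end{equation}

For $l=1$, the first identity shows that $b\mapsto\int b\,d\mu$ factors through one of the finite rank maps $b\mapsto\Pi_1\cL_b\nu_i$. Distinct ergodic measures are linearly independent. So there are at most $e\cdot\operatorname{rank}\Pi_1$ components of order $1$, and hence finitely many ergodic equilibrium $u$-states.

The second identity, together with (Q2) and \eqref{e.expansion}, gives
\begin{equation}\label{e.corr}
\int a\,(b\circ G^n)\,d\mu=\sum_{|\zeta|=1}\zeta^nc_\zeta(a,b)+O\big(\theta^n\|a\|_\alpha\|b\|_\alpha\big),
\end{equation}
where the sum is over eigenvalues of $\cL$. Take $l=1$. By the mean ergodic theorem and the density of H\"older functions in $L^2(\mu)$, every eigenvalue of $(G,\mu)$ occurs in this finite sum.

Now let $\bar\mu$ be an ergodic equilibrium $u$-state. The $N$-th power of an eigenvalue of $(g,\bar\mu)$ is an eigenvalue of each of its components of order $1$. So the eigenvalues of $(g,\bar\mu)$ form a finite group, say of order $l$. Consequently, $\bar\mu=\frac1l\sum_{j<l}g^j_*\mu_0$, where the measures $g^j_*\mu_0$ are distinct and weakly mixing for $g^l$. We call them the \emph{mixing components}. They are components of order $l$.

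Apply \eqref{e.corr} to $\mu_0$, with $n$ a multiple of $l$. By weak mixing, the trigonometric sum is identically equal to $\int a\,d\mu_0\int b\,d\mu_0$ for these $n$. So $\mu_0$ is exponentially mixing for $g^{Nl}$. Replacing $b$ with $b\circ g^{lj}$, $0\le j<N$, gives exponential mixing for $g^l$.

\subsection{Supports}

Assume one of the two additional hypotheses. We first check that $\nu=\nu_e$ has full support in every leaf.

Under homogeneous growth, $\langle\cL^n\eta_0,\chi\rangle$ is bounded away from zero and infinity for every non-zero test function $\chi\ge0$. So $e=1$ and $\langle\nu,\chi\rangle>0$. If instead all leaves are dense, the proper compact $u$-saturated set $X_{e-1}$ is empty. By compactness, $\nu$ then charges every leafwise ball of some fixed radius. Since $\cL\nu=\nu$, it charges every open subset of every leaf. In both cases $X_{e-1}=\emptyset$.

Let $\mu_0$ be a mixing component, of order $l$, and put $F=G^l$. By recurrence, the leaf of almost every $x$ is the increasing union of the sets $F^n(\xi(F^{-n}x))$. By Lemma~\ref{l.led}(3), any $F$-invariant set of full $\mu_0$-measure therefore has full $\nu$-measure in almost every leaf. Applied to $\supp\mu_0$, this shows that the support contains almost every leaf. Taking closures, it is $u$-saturated.

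Let $b\in C^\alpha(M)$. By \eqref{e.expansion},
$$
\langle(b\circ F^n)\nu,\chi_x\rangle=\sum_\zeta\zeta^nc_\zeta(x)+O(\theta^n)
$$
uniformly in $x$. The sum is over finitely many distinct numbers of modulus $1$, and the $c_\zeta$ are continuous. By weak mixing and Birkhoff's theorem, $\frac1n\sum_{j<n}\zeta^{-j}b\circ F^j$ converges $\mu_0$-almost everywhere, to $\int b\,d\mu_0$ if $\zeta=1$ and to $0$ otherwise. The same then holds $\nu$-almost everywhere on almost every leaf. This determines $c_\zeta$ almost everywhere, and hence on the support. So
\begin{equation}\label{e.equi}
\langle(b\circ F^n)\nu,\chi_x\rangle\longrightarrow\langle\nu,\chi_x\rangle\int b\,d\mu_0\quad\text{uniformly for }x\in\supp\mu_0 .
\end{equation}
Note that $\langle\nu,\chi_x\rangle$ is positive and continuous.

If the supports of two mixing components meet, then \eqref{e.equi}, along a common iterate, shows that the two measures are equal. Next, let $y\in\supp\mu_0$, and let $b\ge0$ satisfy $\int b\,d\mu_0>0$. Apply \eqref{e.equi} at $x=F^{-n}(y)$ with $n$ large. It shows that the leaf of $y$ meets $\{b>0\}$. Hence $\supp\mu_0$ is $u$-minimal, and in particular connected.

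Thus the connected components of the supports of the ergodic equilibrium $u$-states are exactly the supports of the mixing components. If every leaf is dense, each of these is $M$, so there is only one mixing component. This proves Theorem~\ref{t.structure}, and with it Theorem~\ref{t.main}.

\section{Potentials with uncountably many equilibrium $u$-states}\label{s.example}

We prove Theorem~\ref{t.sharp}, starting from Smale's derived from Anosov map~\cite{Sma}. Let $A$ be the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $\TT^2$, and let $\lambda_A>2$ be its larger eigenvalue. In eigencoordinates near the origin, put
$$
f_1(x,y)=\big(\lambda_Ax,\ \lambda_A^{-1}y+\psi_1(x)\psi_2(y)\big),
$$
and let $f_1=A$ elsewhere. Here $\psi_1$ and $\psi_2$ are smooth functions with small supports, and
$$
0\le\psi_1\le\psi_1(0)=1,\qquad\psi_2(0)=0,\qquad-\lambda_A^{-1}<\psi_2'\le\psi_2'(0)=1.
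$$
The derivative of $f_1$ is triangular. One diagonal entry is $\lambda_A$, and the other lies in $(0,1+\lambda_A^{-1}]$. As $1+\lambda_A^{-1}<\lambda_A$, the map $f_1$ is a partially hyperbolic diffeomorphism with $u=1$. The origin is a source.

Choose $n$ with $(1+\lambda_A^{-1})^n>\lambda_A$. Then $f=f_1^n\times A$ is partially hyperbolic on $\TT^4$, with $u=1$. The torus $T=\{0\}\times\TT^2$ is normally expanded and nowhere tangent to $E^{uu}$. By~\cite{HPS}, there are a neighborhood $V$ of $T$ and a $C^1$-neighborhood $\cV$ of $f$ such that, for $g\in\cV$, we have $g^{-1}(\overline V)\subset V$, and $T_g=\bigcap_{j\ge0}g^{-j}(V)$ is a torus $C^1$-close to $T$.

The restriction of $g$ to $T_g$ is Anosov, so it has uncountably many ergodic measures. Each local strong-unstable leaf meets $T_g$ at most once, so all these measures have zero $u$-entropy.

Let $\phi_0:\TT^4\to[0,1]$ be smooth, supported in $V$, and equal to $1$ near $T$. Shrinking $\cV$, we have $\phi_0=1$ on every $T_g$. An invariant measure satisfies $\mu(V)=\mu(T_g)$, so $\int\phi_0\,d\mu=\mu(T_g)$. The $u$-pressure is attained by an ergodic measure. Hence, for $s\ge0$,
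$$
\beta(g,s\phi_0)=s,\qquad P^u(g,s\phi_0)=\max\{s,\,P^u(g,0)\}.
$$
If $s<P^u(g,0)$, there is a gap. Otherwise, every invariant measure on $T_g$ is an equilibrium $u$-state. Finally, $P^u(g,0)\le\log\sup\|Dg\|$ is bounded on $\cV$, after shrinking it again, by some $s_0$. Theorem~\ref{t.sharp} holds with $\phi=s_0\phi_0$.

\end{document}
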